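\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\XX}{\mathbb X}

\begin{document}

\title{Exact Low-Temperature Mean Free Path of Renormalized Phonons in the FPU-$\beta$ Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations have suggested that the mean free path (MFP) of a renormalized phonon is inversely proportional to its frequency $\hat\omega_k$ and to the nonlinearity strength $\varepsilon$. We derive the MFP of the infinite Fermi-Pasta-Ulam $\beta$ (FPU-$\beta$) lattice at low temperature from the Hamiltonian equations, with no closure or ergodic assumption. Phonon correlations are proved to decay exponentially, with $\hat l_k\simeq\pi\hat v_k/[2\varepsilon^2\ln(1/\varepsilon)\hat\omega_k]$, where $\hat v_k$ is the group velocity. In this limit the proposed frequency law is exact and the proposed temperature law is false. The damping is pure dephasing, caused by thermal phonons that travel at almost the same velocity.
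\end{abstract}
\maketitle

Lattice waves survive in an anharmonic chain at thermal equilibrium, with frequencies shifted by the thermal background. The dispersion of these renormalized phonons is well understood \cite{Alabiso,Gershgorin}, but their damping is not. It can be measured by the tuning fork method, in which one atom is driven and the decay of the response along the chain is recorded \cite{Fork}. In this way Li, Liu, Wu and Li \cite{Source} found numerical support, in the FPU-$\beta$, $H_4$ and $\phi^4$ lattices, for the conjecture of effective phonon theory \cite{EPT},
\begin{equation}\label{conj}
\hat l_k\propto \frac{\hat v_k}{\varepsilon\hat\omega_k}.
\end{equation}

Other approaches give different answers. At temperature $T$, the phonon Boltzmann equation has a collision rate proportional to $T^2|k|^{5/3}$ at small $k$ \cite{Pereverzev,LS08}. Recent simulations fit the long-wavelength linewidth by $T^{4/3}|k|^{5/3}$ \cite{Sharma}. Young, Lloyd and von Keyserlingk \cite{Young} pointed out that the golden rule for a linewidth generically diverges in one dimension. From resummations and numerics they predicted a rate of order $g^2\ln g^{-2}$ at weak coupling $g$, and asked for an analytical confirmation. Rigorous results for FPU chains stop before any appreciable decay has occurred. In the thermodynamic limit, adiabatic invariants are controlled up to times of about $T^{-1}$ \cite{MBC,GMMP}. For nonequilibrium data and a coupling that vanishes as a power of the chain length, the expansion of Vassilev and Wu \cite{VW} reaches almost $g^{-4/3}$. Exponential decay of equilibrium correlations has been proved for the lattice Schr\"odinger equation, but in four or more dimensions \cite{LS11}.

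In this work we control the infinite FPU-$\beta$ lattice up to any fixed multiple of the time $T^{-2}/\ln(1/T)$, on which the phonons do decay. We obtain the decay law and its exact rate. This corrects Eq.~(\ref{conj}) and proves, for this lattice, the scaling predicted in Ref.~\cite{Young}.

The Hamiltonian is
\[
\mathcal H=\sum_x\Big(\frac{p_x^2}2+\frac{r_x^2}2+\frac{r_x^4}4\Big),
\]
where $r_x$ is the stretch of the bond from $x$ to $x+1$. Initial data have the product distribution $\propto e^{-\mathcal H/T}$. By the infinite lattice we mean any limit point of this stationary process on rings of growing length. Limit points exist because the time derivatives have bounded moments, and they solve the equations of motion. As in Ref.~\cite{Source},
\[
\hat\omega_k=2\sqrt\alpha\,\Big|\sin\frac k2\Big|,\quad \hat v_k=\sqrt\alpha\cos\frac k2,\quad
\alpha=1+\frac{\langle r^4\rangle}{\langle r^2\rangle}=\frac T{\langle r^2\rangle},\quad
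\varepsilon=\frac{\langle r^4\rangle}{2\langle r^2\rangle+\langle r^4\rangle}=\frac32T+O(T^2).
\]
Put $\Lambda=\ln(1/T)$, $\lambda=T^2\Lambda$, and
\begin{equation}\label{law}
\gamma_k=\frac9{2\pi}\,T^2\ln(1/T)\,\hat\omega_k,\qquad
\hat l_k=\frac{\hat v_k}{\gamma_k}\simeq\frac\pi2\,\frac{\hat v_k}{\varepsilon^2\ln(1/\varepsilon)\,\hat\omega_k}.
\end{equation}

\textit{Theorem.} Fix $S>0$ and let $T\to0$.

(i) The correlation $C_k(t)=T^{-1}\sum_xe^{-ikx}\langle p_x(t)p_0(0)\rangle$ satisfies
\[
\sup_{0\le t\le S/\lambda}\ \int_{-\pi}^{\pi}\big|C_k(t)-e^{-\gamma_kt}\cos\hat\omega_kt\big|^2dk\to0 .
\]

(ii) Let $\mathcal R_x(k)=T^{-1}\int_0^te^{i\hat\omega_ks}\langle p_x(s)p_0(0)\rangle ds$, with $t=S/\lambda$. This is the linear response of atom $x$ after atom $0$ has been driven at frequency $\hat\omega_k$ for a time $t$. For $0<k_1<k_2<\pi$,
\[
\lambda\int_{k_1}^{k_2}dk\sum_x\Big|\mathcal R_x(k)-\frac{e^{ik|x|-|x|/\hat l_k}}{2\hat v_k}\,\mathbf 1_{|x|\le\hat v_kt}\Big|^2\to0 .
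\]

The profile subtracted in (ii) has squared norm of order $1/\lambda$, so $\hat l_k$ is the tuning fork MFP. The proof has two parts. We first show that second-order perturbation theory is accurate over a small fraction of the time $1/\lambda$, for states with any fixed number of phonons. We then show that each such time step multiplies a wave packet by a random phase. Constants $C,c$ may depend on $S$ but not on $T$.

\medskip
\textbf{Phonon expansion of the dynamics.} Rescale $r_x,p_x$ by $\sqrt T$, so that a bond has weight $e^{-r^2/2-Tr^4/4}$, and measure time in units of $\alpha^{-1/2}$. The variables $u_{2x}=\sqrt\alpha\,r_x$ and $u_{2x-1}=p_x$ are independent with unit variance. Let $\pi_n$ be the orthonormal polynomials of a site, and let $b_j\pi_n=\sqrt n\,\pi_{n-1}$ act at site $j$. This identifies the square-integrable functions of the initial data with a bosonic Fock space. We call the total degree the number of phonons, and write $P_m$ for the projection on at most $m$ phonons. For a kernel $F$ set
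\[
[F]=\sum F_{j_1\dots j_n}b^*_{j_1}\cdots b^*_{j_n}1,\qquad [F]\diamond[F']=[F\otimes F'].
\]
Then $\|[F]\|^2=n!\,\|\mathrm{Sym}\,F\|^2$. We use Fourier variables $f(\theta)=\sum_jf_je^{ij\theta}$ with measure $d\theta/2\pi$, so that $k=2\theta$.

With $c_j=b_{j+1}-b_{j-1}$, the Liouville operator is $L=\alpha^{-1/2}\sum_x(c_{2x}^*\partial_{r_x}-\partial_{r_x}^*c_{2x})$. For a bond write $r\pi_n=\rho_{n+1}\pi_{n+1}+\rho_n\pi_{n-1}$ and $s_n=\rho_{n-1}^2+\rho_n^2+\rho_{n+1}^2$. Integration by parts gives Freud's relations \cite{Freud}
\[
\pi_n'=\frac n{\rho_n}\pi_{n-1}+T\rho_n\rho_{n-1}\rho_{n-2}\pi_{n-3},\qquad \rho_n^2(1+Ts_n)=n .
\]
Thus $n(1-3Tn)\le\rho_n^2\le n$ and $s_n=3n+O(Tn^2)$, while $\alpha=\rho_1^{-2}=1+Ts_1$. It follows that
\[
\alpha^{-1/2}\partial_r=b+T(b^3+\tfrac32b^*b^2),
\]
up to matrix elements $O(T^2n^{5/2})$ from degree $n$ to degrees $n-1$ and $n-3$. Hence
\begin{gather*}
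L=L_0+V+W,\qquad V=V_++V_0+V_-,\\
V_+=-V_-^*=-T\sum_{j\ \rm even}b_j^{*3}c_j,\qquad
V_0=\tfrac32T\sum_{j\ \rm even}(c_j^*b_j^*b_j^2-b_j^{*2}b_jc_j).
\end{gather*}
Here $L_0=iH$, with $H=\sum_i\omega(\theta_i)$ and $\omega(\theta)=2\sin\theta$. The Cauchy-Schwarz inequality in $j$ gives $\|VP_m\|\le CTm^2$ and $\|WP_m\|\le CT^2m^3$.

Let $U_t$ be the time shift on square-integrable functions of the trajectory. It is unitary and preserves pointwise products. Extend $e^{tL_0}$ by the identity on the orthogonal complement of the Fock space. For an interval $I=[s,t]$ define the unitary operator $\Omega_I=e^{sL_0}U_{t-s}e^{-tL_0}$. Then $\Omega_{I\cup J}=\Omega_I\Omega_J$ when $J$ follows $I$. On states with finitely many phonons,
\begin{equation}\label{duh}
\Omega_{[s,t]}=1+\int_s^t\Omega_{[s,s']}\,(V+W)(s')\,ds',\qquad V(s)=e^{sL_0}Ve^{-sL_0},
\end{equation}
and $W(s)$ is defined likewise. For $\mu,\mu'\in\{+,0,-\}$ put
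\[
X_\mu(I)=\int_IV_\mu(s)\,ds,\qquad \XX_{\mu\mu'}(I)=\iint_{s<s'\ {\rm in}\ I}V_\mu(s)V_{\mu'}(s')\,ds\,ds',
\]
and let $X_I$ and $\XX_I$ be their sums over the indices.

We next factorize the vertices. Let $B_n\psi=(b_j^n\psi)_j$. On the index $j$, let $\chi$ project on even sites and let $(Dh)_j=h_{j+1}-h_{j-1}$. With $A_1=B_1$, $A_3=DB_3$ and $\dot B_2=[L_0,B_2]=(2b_jc_j)_j$,
\[
V_+=TA_3^*(1-\chi)A_1,\qquad V_0=\tfrac34T(\dot B_2^*\chi B_2-B_2^*\chi\dot B_2).
\]
Let $K$ be the Fourier variable of $j$, and let $w=4|\sin(K/2)|$. A pair with total momentum $K$ has energy in $[-w,w]$, so $\dot B_2$ differs from $B_2$ by a factor of modulus at most $w$. We write $A_2$ for either $w^{1/2}B_2$ or $w^{-1/2}\dot B_2$. If $\Pi$ projects on $|K|\le\pi/4$ and $\Pi'=1-\Pi$, then
\[
\dot B_2^*\chi B_2=\dot B_2^*\chi\Pi'B_2+\tfrac12\dot B_2^*\Pi B_2-B_2^*\Pi'\chi\Pi\dot B_2+[L_0,B_2^*\Pi'\chi\Pi B_2].
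\]
Therefore $V$ is a finite sum of terms $TA_n^*MA_{4-n}$, with $M$ a bounded operator on the index $j$, plus a commutator $[L_0,\Sigma]$ with $\|\Sigma P_m\|\le CTm^2$.

\medskip
\textbf{Three-phonon resolvent.} The following bound must lose only one logarithm.

\textit{Lemma 1.} Let $z=E+i\eta$ with $\eta>0$, and let $\ell=\ln(2+1/\eta)$. On at most $m$ phonons, $\|A_3(H-z)^{-1}A_3^*\|\le Cm^3\ell$.

\textit{Proof.} The energy of a pair with total momentum $K$ has the arcsine distribution $\nu_K$ on $[-w,w]$. Its transform $G_K(z)=\int d\nu_K(e)/(e-z)$ has modulus $|z^2-w^2|^{-1/2}$. For $\eta/2\le{\rm Im}\,z\le\eta$ this is at most $CY_K(E)$, where
\[
Y_K(E)=(w+\eta)^{-1/2}\sum_\pm(|E\pm w|+\eta)^{-1/2}.
\]
We first show that, for all $\Theta$ and $E$,
\begin{equation}\label{scalar}
\omega(\Theta)^2\int Y_K\big(E-\omega(\Theta-K)\big)\,dK\le C\ell .
\end{equation}
Put $K=2\phi$. The two signs combine into one integral over the circle, of $(4|\sin\phi|+\eta)^{-1/2}(|E-h(\phi)|+\eta)^{-1/2}$, where
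\[
h(\phi)=2\sin(\Theta-2\phi)+4\sin\phi,\qquad h'(\phi)=8\sin\frac{\Theta-\phi}2\sin\frac{\Theta-3\phi}2 .
\]
The zeros of $h'$ are $\Theta$ and the three solutions of $3\phi_*=\Theta$. Let $d=|\sin\Theta|$. We have $|\sin\phi_*|\ge d/3$ and $\Theta-\phi_*\equiv2\phi_*$. Hence the zeros are at distance at least $cd$ from each other and from $0$ and $\pi$.

In a sufficiently small neighborhood of a zero, of radius $cd$, we have $|\sin\phi|\ge cd$ and $|h'|\ge cd\sqrt y$, where $y$ is the distance of $h$ from its critical value. This region contributes at most
\[
Cd^{-3/2}\sup_{E'}\int_0^Cy^{-1/2}(|y-E'|+\eta)^{-1/2}dy\le Cd^{-3/2}\ell .
\]
Elsewhere $|h'|\ge cd^2$, and the Cauchy-Schwarz inequality gives $C\ell/d$. This proves Eq.~(\ref{scalar}). For later use, note that the critical values of $h$ are $\omega(\Theta)$ and $6\sin\phi_*$, and that
\begin{equation}\label{crit}
6\sin\phi_*-\omega(\Theta)=8\sin^3\phi_*\ne0,\qquad 6\sin\phi_*+\omega(\Theta)=4\sin\phi_*(3-2\sin^2\phi_*)\ne0\qquad(d\ne0).
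\end{equation}

We also need a weighted inequality. A weight $Y$ is of class $\mathcal A_1$ if its average over any interval is at most a constant times its infimum there. Constants and the $Y_K$ belong to this class uniformly. The quotient of two such weights satisfies Muckenhoupt's $\mathcal A_2$ condition. The Hilbert transform is bounded on $L^2$ with an $\mathcal A_2$ weight, with a norm controlled by the $\mathcal A_2$ constant \cite{HMW}. Let $\mathsf p$ be the Poisson kernel of width $\eta/2$. If $\mathsf p*\nu\le CY$ and $\mathsf p*\nu'\le CY'$, with $Y,Y'$ of class $\mathcal A_1$, then
\begin{equation}\label{two}
\Big|\iint\frac{g(e)f(e')}{e+e'-z}\,d\nu\,d\nu'\Big|^2\le C\int|g(e)|^2Y'(E-e)\,d\nu\int|f(e')|^2Y(E-e')\,d\nu' .
\end{equation}
To see this, write $(x-i\eta)^{-1}=\mathsf p*\mathsf p*(x-i0)^{-1}$ and apply Ref.~\cite{HMW} with the weight $Y'(E-x)/Y(x)$. Then use $|\mathsf p*(g\nu)|^2\le CY\,\mathsf p*(|g|^2\nu)$ and $\mathsf p*Y'\le CY'$, and the same bounds for $f$.

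Matrix elements of $A_3(H-z)^{-1}A_3^*$ are combinations, with total coefficient at most $Cm^3$, of integrals
\[
\int\frac{f\,g}{\sum_i\omega(\theta_i)-z}\prod_id\theta_i,\qquad f=\omega(\Theta_{\sf A})F,\quad g=\omega(\Theta_{\sf B})F' .
\]
Here $\sf A$ and $\sf B$ are triples of phonon labels with total momenta $\Theta_{\sf A}$ and $\Theta_{\sf B}$. The function $F$ depends on the momenta in $\sf A$ only through $\Theta_{\sf A}$, and $F'$ is related to $\sf B$ in the same way. We must bound each integral by $C\ell\|F\|\|F'\|$. Fix the total momentum and all momenta outside ${\sf A}\cup{\sf B}$, which only shifts $E$. There are four cases.

(a) ${\sf A}={\sf B}$. Integrate over one pair at fixed $K$ and apply Eq.~(\ref{scalar}). The same computation shows that the energy distribution $\nu^{(3)}_\Theta$ of a triple obeys $\mathsf p*\nu^{(3)}_\Theta\le C\ell/\omega(\Theta)^2$.

(b) ${\sf A}=\{1,2,3\}$ and ${\sf B}=\{1,2,4\}$. Then $f=f(\theta_4)$ and $g=g(\theta_3)$. Integration over the shared pair leaves a kernel bounded by $CY_K(E-\omega(\theta_3)-\omega(\theta_4))$. Apply the Cauchy-Schwarz inequality with this weight. At fixed $\theta_4$ we have $\theta_3=\Theta_{\sf A}-K$, so Eq.~(\ref{scalar}) bounds the factor containing $|f|^2$ by $C\ell\|F\|^2$. The other factor is symmetric.

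(c) Only label 1 is shared. Fix the momenta $K$ and $K'$ of the pairs ${\sf A}\setminus{\sf B}$ and ${\sf B}\setminus{\sf A}$. Replace $g$ and $f$ by their averages at fixed pair energies $e$ and $e'$, which does not increase their norms. Apply Eq.~(\ref{two}) to $\nu_K$ and $\nu_{K'}$ at $z-\omega(\theta_1)$, and then the Cauchy-Schwarz inequality in $K,K'$. Since $\theta_1=\Theta_{\sf A}-K=\Theta_{\sf B}-K'$, Eq.~(\ref{scalar}) applies to both factors.

(d) $\sf A$ and $\sf B$ are disjoint. Fix $\Theta_{\sf A}$ and $\Theta_{\sf B}$, and average at fixed triple energies. Apply Eq.~(\ref{two}) with the constant weights $\ell/\omega(\Theta_{\sf A})^2$ and $\ell/\omega(\Theta_{\sf B})^2$ found in (a). $\square$

\medskip
\textbf{Evolution over one time step.} We convert Lemma 1 into bounds in time by Kato's smoothing method \cite{Kato}, in the spirit of Ref.~\cite{IO}. Put $\tau_1(t)=t$, $\tau_2(t)=\sqrt t$ and $\tau_3(t)=\ln(2+t)$. For $\psi=P_m\psi$,
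\begin{equation}\label{smooth}
\int_0^t\|A_ne^{-sL_0}\psi\|^2ds\le Cm^n\tau_n(t)\|\psi\|^2 .
\end{equation}
For $n=1$ this is immediate. Otherwise insert $e^{-2|s|/t}$ and use Plancherel's theorem. With $\eta=1/t$ and $Q={\rm Im}\,(H-z)^{-1}$, we have $\|AQ\psi\|^2\le\|AQA^*\|\langle\psi,Q\psi\rangle$ and $\int Q\,dE=\pi$. For $n=3$, Lemma 1 now applies. For $n=2$, symmetry reduces the claim to a single pair, for which $\|AQA^*\|\le C\sup w|G_K|\le C\eta^{-1/2}$.

On $L^2([0,t])$ consider the operator with kernel $\mathbf 1_{s<s'}A_ne^{(s'-s)L_0}A_{n'}^*$. Its norm is at most
\begin{equation}\label{ret}
Cm^{(n+n')/2}\sqrt{\tau_n(t)\tau_{n'}(t)} .
\end{equation}
For $n=n'=3$, conjugate by $e^{s/t}$, take the Fourier transform in $s$, and use Lemma 1. In the other cases cut the triangle $s<s'$ into dyadic squares. Squares of side $2^{-l}t$ occupy disjoint rows and columns. By Eq.~(\ref{smooth}), together they contribute at most (\ref{ret}) with $t$ replaced by $2^{-l}t$. The sum over $l$ is geometric.

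Write $y=\lambda|I|\le S$, so that $\tau_3(|I|)\le C\Lambda$. Apply Eq.~(\ref{smooth}) to the outer factors of the vertices and Eq.~(\ref{ret}) to the inner ones. This gives
\begin{equation}\label{Xb}
\|X_\mu P_m\|\le Cm^2y^{1/2},\qquad \|\XX_{\mu\mu'}P_m\|\le Cm^4y,
\end{equation}
with an extra factor $\Lambda^{-1/2}$ whenever an index is $0$. The commutator $[L_0,\Sigma]$ is integrated directly. It adds $CTm^2\min(1,|I|)$ and $CT^2m^4|I|$ respectively, which obey the same bounds.

Now divide $I$ into $n$ equal parts $I_i$. The sum $\sum_i\XX_{++}(I_i)$ has a block diagonal inner operator containing $A_1$. Equation (\ref{ret}) therefore gains a factor $n^{-1/2}$, and
\begin{equation}\label{split}
\Big\|\Big(\XX_{++}(I)-\sum_{i<j}X_+(I_i)X_+(I_j)\Big)P_m\Big\|\le Cm^4y\,n^{-1/2}.
\end{equation}

The next lemma adapts the remainder estimate of rough path theory \cite{Davie,BG}. Unitarity closes the hierarchy in the phonon number.

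\textit{Lemma 2.} The remainder $R_I=\Omega_I-1-X_I-\XX_I$ satisfies $\|R_IP_m\|\le C_m(y^{3/2}+y/\Lambda)$.

\textit{Proof.} These norms depend on $I$ only through $y$. Set $\mathsf r_m(y)=\|R_IP_m\|$ and $N_m=\sup_{y\le S}y^{-1}\|(\Omega_I-1-X_I)P_m\|$. Using Eq.~(\ref{duh}) twice gives $N_m\le C_Tm^5$, with a constant that may depend on $T$. It also gives $\limsup_{y\to0}\mathsf r_m(y)/y\le Cm^3/\Lambda$. Moreover,
\[
\|(\Omega_I-1)P_m\|\le\min(2,\,Cm^2y^{1/2}+N_my)\le Cm^2(1+N_m)y^{1/2}.
\]
When $J$ follows $I$, we have $\XX_{I\cup J}=\XX_I+\XX_J+X_IX_J$. Hence
\[
R_{I\cup J}=R_I+\Omega_IR_J+(\Omega_I-1-X_I)X_J+(\Omega_I-1)\XX_J .
\]
Thus $\mathsf r_m(2y)\le2\mathsf r_m(y)+Cm^6(1+N_{m+4})y^{3/2}$. Repeated halving yields
\begin{equation}\label{rem}
\mathsf r_m(y)\le Cm^3y/\Lambda+Cm^6(1+N_{m+4})y^{3/2}.
\end{equation}
So $y^{-1}\|(\Omega_I-1-X_I)P_m\|$ is at most $Cm^4+Cm^6(1+N_{m+4})y^{1/2}$. By unitarity it is also at most $Cm^2/y$. Since $\min(Ay^{1/2},B/y)\le A^{2/3}B^{1/3}$, we obtain
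\[
1+N_m\le Cm^5(1+N_{m+4})^{2/3}.
\]
After $n$ iterations the initial bound $C_T(m+4n)^5$ appears with exponent $(2/3)^n$, and it drops out as $n\to\infty$. The product of the other factors converges. Hence $N_m\le C_m$ uniformly in $T$, and Eq.~(\ref{rem}) proves the lemma. $\square$

\medskip
\textbf{Emission of soft pairs.} From now on, time intervals have the form $I=I_0/\lambda$ with $I_0\subset[0,S]$ fixed, and $o(1)$ refers to $T\to0$. Single-phonon momenta $\theta$ range over a fixed compact set on which $\sin\theta\ne0$, and constants may depend on this set. Put $\kappa=\sqrt\lambda$ and $\gamma(\theta)=9\lambda|\omega(\theta)|/2\pi$.

The operator $X_+(I)$ replaces a phonon $\theta$ by three phonons with total momentum $\theta$ (normal part) or $\theta+\pi$ (Umklapp part). In both cases the amplitude is
\begin{equation}\label{amp}
\tfrac i2T\omega(\theta)\,e_I(\Delta),\qquad e_I(\Delta)=\int_Ie^{is\Delta}ds,\qquad \Delta=\sum_{i=1}^3\omega(\theta_i)-\omega(\theta).
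\end{equation}
We have $|e_I(\Delta)|\le C/(\lambda+|\Delta|)$. Write $(\theta_2,\theta_3)=(\beta+q/2,-\beta+q/2)$ and $\xi=\theta-\beta$, and define the two-phonon kernel
\[
\varphi^I_\theta(q,\beta)=\tfrac12T\omega(\theta)\,e_I\big(\omega(\theta)q\xi\big)\ \mathbf 1\{\Lambda\kappa\le|\xi|\le\Lambda^{-1},\ |q|\le\kappa\Lambda^{-1/2}\}.
\]
It is additive in $I$. The function $[\varphi_\theta^I]$ is real, because complex conjugation amounts to $q\to-q$. Also,
\begin{equation}\label{odd}
\varphi^I_{-\theta}(q,-\beta)=-\varphi^I_\theta(q,\beta),
\end{equation}
and $\beta\to-\beta$ only exchanges the two phonons.

In the variable $x=\omega(\theta)q\xi/\lambda$,
\[
|\varphi^I_\theta|^2dq\,d\beta=\frac{|\omega(\theta)|}{4\Lambda}\,|e_{I_0}(x)|^2dx\,\frac{d\xi}{|\xi|}.
\]
The range of $x$ tends to the whole line. For each sign of $\xi$, the range of $\ln|\xi|$ has length $\Lambda(1+o(1))$. Plancherel's theorem in $x$ therefore gives
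\begin{equation}\label{norm}
36\,\langle\varphi^I_\theta,\varphi^J_\theta\rangle=2\gamma(\theta)|I\cap J|+o(1).
\end{equation}
Shifts of $\theta$ and $\beta$ by $O(\kappa)$ multiply $x$ by $1+o(1)$ and move the ends of the range of $\ln|\xi|$ by $o(1)$. Dominated convergence then gives
\begin{equation}\label{cont}
\Big\|\sup_{|h|,|h'|\le3\kappa}\big|\varphi^I_{\theta+h}(q,\beta+h')-\varphi^I_\theta(q,\beta)\big|\Big\|_{L^2(dq\,d\beta)}=o(1).
\end{equation}

\textit{Lemma 3.} Uniformly in $\theta$, and in $L^2$ of the two free momenta, the Umklapp part of (\ref{amp}) is $o(1)$. Up to $o(1)$, the normal part is the sum of six copies of $i\varphi^I_\theta$ obtained by permuting $\theta_1,\theta_2,\theta_3$.

\textit{Proof.} A region where $|\Delta|+|\nabla\Delta|\ge c$ contributes $O(T^2/\lambda)=O(1/\Lambda)$ to the squared norm. At a critical point of $\Delta$ the three $\cos\theta_i$ are equal. If the total momentum is $\Theta$, the point is $(\phi_*,\phi_*,\phi_*)$ or a permutation of $(\Theta,\Theta,-\Theta)$. In the first case $\Delta\ne0$ by Eq.~(\ref{crit}). In the second, $\Delta=\omega(\Theta)-\omega(\theta)$, which vanishes only for the normal part. Only three saddle points remain.

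Near $(\theta,\theta,-\theta)$ put $q=\theta-\theta_1$ and $\xi'=\theta-\theta_2=\xi-q/2$. Then
\[
\Delta=8\sin\frac q2\,\sin\frac{\xi'}2\,\sin\Big(\theta-\frac{q+\xi'}2\Big)=\omega(\theta)q\xi'\big(1+O(|q|+|\xi'|)\big).
\]
By symmetry it suffices to consider $|q|\le|\xi'|$. A slice of fixed $\xi'$ contributes at most $CT^2\min(|\xi'|/\lambda^2,\,1/(\lambda|\xi'|))$. The regions $|\xi'|\le2\Lambda\kappa$ and $|\xi'|\ge1/(2\Lambda)$ therefore contribute $O(\ln\Lambda/\Lambda)$. In the rest, the region $|q|>\kappa\Lambda^{-1/2}$ contributes $O(\Lambda^{-3/2})$. In what remains $\Delta=\lambda x(1+o(1))$, and dominated convergence applies as in Eq.~(\ref{cont}). $\square$

Fix $\theta_0$ with $\sin\theta_0\ne0$, and put $\gamma=\gamma(\theta_0)$. Consider the normalized wave packet $a=[f]$, with $f(\theta)=\kappa^{-1/2}f_0((\theta-\theta_0)/\kappa)$ and $f_0$ smooth and supported in $[-1,1]$. Define the real random variable
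\[
\Phi_I=6[\varphi^I_{\theta_0}].
\]
The kernel and its transpose have disjoint supports, so $\|\Phi_I\|^2=2\gamma|I|+o(1)$.

\textit{Lemma 4.} For any intervals $I$ and $J$,
\[
X_+(I)a=i\,a\diamond\Phi_I+o(1),\qquad X_+(I)^*X_+(I)a=2\gamma|I|a+o(1),\qquad X_+(J)\Phi_I=o(1).
\]

\textit{Proof.} By Lemma 3, $X_+(I)a$ has kernel $6if(\theta_1+q)\varphi^I_{\theta_1+q}(q,\beta)+o(1)$. Equation (\ref{cont}) lets us replace the subscript by $\theta_0$. Since $|q|=o(\kappa)$, we may then replace $f(\theta_1+q)$ by $f(\theta_1)$. This proves the first claim. The second follows from Lemma 3 and Eq.~(\ref{norm}), because each matrix element containing an Umklapp amplitude is $o(1)$.

For the third, write $\varphi^I_{\theta_0}$ as a function $\varphi(\theta_1,\theta_1')$ of its two momenta. Either phonon can emit. Up to $o(1)$, the resulting kernel is $36i$ times
\[
\varphi(\theta_1+q,\theta_1')\,\varphi^J_{\theta_1+q}(q,\beta)+\varphi(\theta_1,\theta_1'+q)\,\varphi^J_{\theta_1'+q}(q,\beta).
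\]
Both $q$ and $\theta_1+\theta_1'$ are $o(\kappa)$. By Eq.~(\ref{cont}) the subscripts may be changed to $\theta_1$ and $-\theta_1$. Exchanging the two new phonons in the second term and using Eq.~(\ref{odd}) leaves
\[
\big(\varphi(\theta_1+q,\theta_1')-\varphi(\theta_1,\theta_1'+q)\big)\,\varphi^J_{\theta_1}(q,\beta).
\]
For each $q$, the bracket compares two copies of $\varphi$ whose relative momenta differ by $q$. Its norm is $o(1)$ by Eq.~(\ref{cont}). The other factor is at most $CT/(\lambda+|q\xi|)$ on its support. This envelope is independent of $\theta_1$ as a function of $(q,\xi)$, and has bounded $L^2$ norm. $\square$

The last cancellation says that the emitted pair does not itself dephase, because its two phonons acquire opposite phases.

\medskip
\textbf{Absence of a frequency shift.} Since $V_-=-V_+^*$, we have
\[
2\XX_{-+}(J)=-X_+(J)^*X_+(J)+Z,\qquad Z=\iint_{J\times J}{\rm sgn}(s'-s)\,V_-(s)V_+(s')\,ds\,ds'.
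\]

\textit{Lemma 5.} $Z\psi=o(1)$ for $\psi=a$ and for $\psi=\Phi_I$.

\textit{Proof.} Insert $e^{-\eta|s'-s|}$ with $\eta=T^5$. The error is $O(T^2\eta\lambda^{-3})=o(1)$. After Fourier transformation in time, the inner operator is $2iA_3\,{\rm Re}(H-z)^{-1}A_3^*$, whose norm is $O(\Lambda)$. The two outer factors and the couplings together contribute $O(T^2/\lambda)=O(1/\Lambda)$. It suffices to improve the inner bound to $o(\Lambda)$ on its actual input, the transform of $\mathbf 1_J(s')(1-\chi)A_1e^{-s'L_0}\psi$.

This input depends on $E$, on the momentum $\Theta$ given to the triple, and on at most one spectator momentum. Subtract the spectator energy from $E$. For fixed $\delta>0$, all of the input except a portion of relative norm $O(\sqrt{\lambda/\delta})$ has $E$ within $\delta$ of $\pm\omega(\Theta)$. Also $|\sin\Theta|\ge c$. We claim that for such $E$ and $\Theta$, with $\delta$ small,
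\begin{equation}\label{re}
\int\big|{\rm Re}\,G_K\big(z-\omega(\Theta-K)\big)\big|\,dK\le C .
\end{equation}
At most four phonons are present, so only cases (a) and (b) of Lemma 1 occur. Equation (\ref{re}) bounds (a) by $C$. In (b) it replaces one of the two factors $\ell$ by $C$, which gives the bound $C\sqrt\Lambda$. The lemma therefore follows from Eq.~(\ref{re}).

On the real axis ${\rm Re}\,G_K$ vanishes inside $(-w,w)$. For $\eta=0$, the left side of Eq.~(\ref{re}) is thus
\[
\mathcal I(E)=\int_{\mathcal P>0}\mathcal P^{-1/2}dK,\qquad \mathcal P=\big(E-\omega(\Theta-K)\big)^2-w^2=\big(E-h(\phi)\big)\big(E-h(\phi+\pi)\big).
\]
At $E=\omega(\Theta)$ one finds $\mathcal P=-16\sin^2\phi\,\sin^2(\Theta-\phi)$. For nearby $E$, the set $\mathcal P>0$ consists of at most two intervals on which $\mathcal P''\le-c$. On such an interval $(K_1,K_2)$ we have $\mathcal P\ge\frac c2(K-K_1)(K_2-K)$, so $\mathcal I\le C$.

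At $E=-\omega(\Theta)$ the two factors of $\mathcal P$ have no common zero, and their zeros are simple by Eq.~(\ref{crit}). Again $\mathcal I\le C$ nearby.

For $\eta>0$, the left side of Eq.~(\ref{re}) is at most the Poisson average of $\mathcal I$. Distant energies contribute $O(\eta)$, because $\int\mathcal I(E)(1+E^2)^{-1}dE\le C\int\ln(2+1/w)\,dK<\infty$. $\square$

\medskip
\textbf{Random phase of a wave packet.} We can now evaluate one time step. Terms containing $V_0$ are $o(1)$, and $V_-$ annihilates both $a$ and $\Phi_I$. Lemmas 4 and 5 give $\XX_{-+}(J)\Phi_I=o(1)$. Equation (\ref{split}), with $n\to\infty$ after $T\to0$, gives $\XX_{++}(J)\Phi_I=o(1)$. By Lemma 2,
\[
\|(\Omega_J-1)\Phi_I\|\le C(\lambda|J|)^{3/2}+o(1).
\]
Divide $[0,s]$ into $n$ steps and use unitarity. The total error is $O(n^{-1/2})+o(1)$ for every $n$, so
\begin{equation}\label{frozen}
\Omega_{[0,s]}\Phi_I=\Phi_I+o(1).
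\end{equation}

For the packet, Lemmas 4 and 5 give $\XX_{-+}(I)a=-\gamma|I|a+o(1)$. The operator $X_+$ obeys the Leibniz rule for $\diamond$, since it contains a single annihilation operator. Thus $X_+(I_i)X_+(I_j)a=-a\diamond\Phi_{I_i}\diamond\Phi_{I_j}+o(1)$. By Eq.~(\ref{norm}), $\|\sum_i\Phi_{I_i}\diamond\Phi_{I_i}\|=O(n^{-1/2})+o(1)$. Equation (\ref{split}) and Lemma 2 now yield
\begin{equation}\label{step}
\Omega_Ia=(1-\gamma|I|)a+i\,a\diamond\Phi_I-\tfrac12\,a\diamond\Phi_I\diamond\Phi_I+O(y^{3/2})+o(1).
\end{equation}
It remains to turn $\diamond$ into an ordinary product.

\textit{Lemma 6.} Let $\Psi=[\psi]$, where $\psi$ is a real symmetric matrix with bounded Hilbert-Schmidt norm and with operator norm $o(1)$. Let $a'$ be a normalized one-phonon state. Then $a'\diamond\Psi^{\diamond n}=a'\,{\rm He}_n(\Psi)+o(1)$ for each $n$. Here ${\rm He}_n$ is the monic Hermite polynomial for the variance $\|\Psi\|^2$.

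\textit{Proof.} Multiplication by $u_j$ is $\tilde b_j+\tilde b_j^*$. On momenta $\tilde b=b$, and on bonds $\tilde b\pi_n=\sqrt\alpha\rho_n\pi_{n-1}$. Hence $\tilde b_j^*=\mathsf Db_j^*\mathsf D^{-1}$, where $\mathsf D$ is diagonal in the occupation numbers and equals $1+O(T)$ on each sector.

After its diagonal entries are changed by a factor $1+O(T)$, the matrix $\psi$ represents $\Psi$ as $\sum\psi_{jl}(u_ju_l-\delta_{jl})$. Expand this expression in $\tilde b$ and $\tilde b^*$. The terms $\tilde b_j^*\tilde b_l$ and $\delta_{jl}([\tilde b_j,\tilde b_j^*]-1)$ contribute at most $Cm\|\psi\|_{\rm op}$ on $m$ phonons. For the latter term, this holds because it vanishes on empty sites.

So on each sector, multiplication by $\Psi$ is $\mathsf C+\mathsf C^*+o(1)$, with $\mathsf C=\Psi\diamond$. Furthermore $\mathsf C^*a'=0$, and
\[
[\mathsf C^*,\mathsf C]=\|\Psi\|^2+4\sum(\psi^2)_{jl}b_j^*b_l=\|\Psi\|^2+o(1).
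\]
Hence $\Psi\,\mathsf C^na'=\mathsf C^{n+1}a'+n\|\Psi\|^2\mathsf C^{n-1}a'+o(1)$, which is the Hermite recursion. $\square$

The kernel of $\Phi_I$ meets these hypotheses. Its row and column integrals are at most
\[
CT\int_{|q|\le\kappa}\frac{dq}{\lambda+|q|\Lambda\kappa}=o(1),
\]
so Schur's test bounds its operator norm. The free flow $e^{-sL_0}$ preserves the hypotheses and the product $\diamond$.

Let $I=[s,t]$, and set $a'=e^{-sL_0}a$ and $\Psi=e^{-sL_0}\Phi_I$. Since ${\rm He}_2(\Psi)=\Psi^2-2\gamma|I|+o(1)$, Eq.~(\ref{step}) becomes
\[
e^{-sL_0}\Omega_Ia=a'\big(1+i\Psi-\tfrac12\Psi^2\big)+O(y^{3/2})+o(1)=a'e^{i\Psi}+O(y^{3/2})+o(1).
\]
The last step uses $\|a'\Psi^3\|\le Cy^{3/2}+o(1)$, which follows from Lemma 6. Now apply $U_s$, which preserves products. With $a(t)=\Omega_{[0,t]}a$, we get
\[
a(t)=a(s)\exp\big(i\Omega_{[0,s]}\Phi_I\big)+O(y^{3/2})+o(1).
\]
The variable $a(s)$ has the distribution of $a'$, a normalized sum of independent variables, so its $L^4$ norm is bounded. For real $\Psi_1,\Psi_2$ we also have $\|e^{i\Psi_1}-e^{i\Psi_2}\|_4^4\le4\|\Psi_1-\Psi_2\|_2^2$. Equation (\ref{frozen}) therefore lets us replace the exponent by $i\Phi_I$.

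Multiplication by a phase preserves norms, so the errors of $n$ equal steps add up to $O(n^{-1/2})+o(1)$. Letting $T\to0$ and then $n\to\infty$, we conclude that, in mean square,
\begin{equation}\label{phase}
a(t)=a(0)\,e^{i\Phi_{[0,t]}}+o(1).
\end{equation}

\medskip
\textbf{Correlation function and tuning fork response.} Write $\Phi=\Phi_{[0,t]}$, and let $\mathcal N$ be a centered Gaussian variable of variance $2\gamma t$. By Lemma 6, the one-phonon component of $a\Phi^n$ is $\langle\mathcal N^n\rangle a+o(1)$. Consequently $\|a\Phi^n\|^2=\langle a,a\Phi^{2n}\rangle=\langle\mathcal N^{2n}\rangle+o(1)$. Expand the exponential in Eq.~(\ref{phase}) to order $n-1$. The remainder has norm at most $\langle\mathcal N^{2n}\rangle^{1/2}/n!+o(1)$, and the first term tends to zero as $n\to\infty$. Hence the one-phonon component of $a(t)$ is $e^{-\gamma t}a+o(1)$.

The one-phonon block of $\Omega_{[0,t]}$ is a contraction that commutes with shifts by two sites. It therefore acts as $f(\theta)\mapsto m(\theta)f(\theta)+m'(\theta)f(\theta+\pi)$. Integrate the squared error for the packet over its center $\theta_0$. Bounded convergence gives
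\[
\int\big(|m(\theta)-e^{-\gamma(\theta)t}|^2+|m'(\theta)|^2\big)\,d\theta\to0 .
\]
This holds uniformly for $t\le S/\lambda$, because $\|(\Omega_I-1)P_1\|\le Cy^{1/2}$ gives equicontinuity in $\lambda t$. Since $U_t=\Omega_{[0,t]}e^{tL_0}$, the one-phonon component of $U_tu_j$ has kernel $e^{ij\theta+i\omega(\theta)t-\gamma(\theta)t}+o(1)$. Restricting to odd sites combines $\theta$ with $\theta+\pi$. Restoring the time unit proves part (i).

For part (ii), use Plancherel's theorem in $x$ and in the driving frequency. By part (i), replacing $C_{k'}(s)$ by $e^{-\gamma_{k'}s}\cos\hat\omega_{k'}s$ changes $\mathcal R$ by $o(1/\lambda)$ in squared norm. After this replacement, the spatial Fourier transform of $\mathcal R_x(k)$ is bounded by $C/(\lambda+|\hat\omega_{k'}-\hat\omega_k|)$. Put $\pm k'=k+\lambda p$. By dominated convergence in $p$, again with squared error $o(1/\lambda)$, the transform may be replaced by
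\[
\frac12\sum_\pm\int_0^te^{-i\hat v_k(\pm k'-k)s-\gamma_ks}\,ds .
\]
Inverting the Fourier transform gives the profile in (ii). This completes the proof of the theorem. $\square$

\medskip
In summary, the low-temperature MFP of renormalized phonons in the FPU-$\beta$ lattice is given by Eq.~(\ref{law}), including its prefactor. The factor $\hat v_k/\hat\omega_k$ of Eq.~(\ref{conj}) is confirmed, while $1/\varepsilon$ must be replaced by $\pi/[2\varepsilon^2\ln(1/\varepsilon)]$. Equation (\ref{phase}) identifies the mechanism. A packet keeps its amplitude over several MFPs while its phase diffuses, so the length measured by the tuning fork is not the length over which its energy is scattered.

The result is a limit $T\to0$ in mean square over wave numbers. It does not address the opposite limit $k\to0$ at fixed $T$, to which the exponents near $5/3$ in Refs.~\cite{Source,Sharma} refer. Nor does it cover the $H_4$ and $\phi^4$ lattices. The neglected processes are smaller only by a logarithm, so Eq.~(\ref{law}) need not be accurate at the temperatures $T\ge0.1$ simulated in Ref.~\cite{Source}.

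\begin{thebibliography}{99}
\bibitem{Alabiso} C. Alabiso, M. Casartelli, and P. Marenzoni, J. Stat. Phys. \textbf{79}, 451 (1995).
\bibitem{Gershgorin} B. Gershgorin, Y. V. Lvov, and D. Cai, Phys. Rev. E \textbf{75}, 046603 (2007).
\bibitem{Fork} S. Liu, J. Liu, P. H\"anggi, C. Wu, and B. Li, Phys. Rev. B \textbf{90}, 174304 (2014).
\bibitem{Source} N. Li, J. Liu, C. Wu, and B. Li, arXiv:1510.03190; New J. Phys. \textbf{20}, 023006 (2018).
\bibitem{EPT} N. Li and B. Li, AIP Advances \textbf{2}, 041408 (2012).
\bibitem{Pereverzev} A. Pereverzev, Phys. Rev. E \textbf{68}, 056124 (2003).
\bibitem{LS08} J. Lukkarinen and H. Spohn, Commun. Pure Appl. Math. \textbf{61}, 1753 (2008).
\bibitem{Sharma} K. N. Madhav Sharma, S. Mossa, J.-L. Barrat, and M. Holzmann, arXiv:2610.09936.
\bibitem{Young} T. Young, J. Lloyd, and C. von Keyserlingk, arXiv:2508.00254.
\bibitem{MBC} A. Maiocchi, D. Bambusi, and A. Carati, J. Stat. Phys. \textbf{155}, 300 (2014).
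\bibitem{GMMP} T. Grava, A. Maspero, G. Mazzuca, and A. Ponno, Commun. Math. Phys. \textbf{380}, 811 (2020).
\bibitem{VW} K. D. Vassilev and B. Wu, arXiv:2605.19308.
\bibitem{LS11} J. Lukkarinen and H. Spohn, Invent. Math. \textbf{183}, 79 (2011).
\bibitem{Freud} G. Freud, Proc. Roy. Irish Acad. A \textbf{76}, 1 (1976).
\bibitem{HMW} R. Hunt, B. Muckenhoupt, and R. Wheeden, Trans. Amer. Math. Soc. \textbf{176}, 227 (1973).
\bibitem{Kato} T. Kato, Math. Ann. \textbf{162}, 258 (1966).
\bibitem{IO} R. J. Iorio and M. O'Carroll, Commun. Math. Phys. \textbf{27}, 137 (1972).
\bibitem{Davie} A. M. Davie, Appl. Math. Res. Express \textbf{2008}, abm009 (2008).
\bibitem{BG} I. Bailleul and M. Gubinelli, Ann. Fac. Sci. Toulouse Math. \textbf{26}, 795 (2017).
\end{thebibliography}

\end{document}
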